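\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{alg}
  {\par\medskip\noindent\rule{\textwidth}{.5pt}\begin{algorithm}}
  {\end{algorithm}\vspace{-2ex}\noindent\rule{\textwidth}{.5pt}\par\medskip}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\zo}{\{0,1\}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Eval}{\mathrm{Eval}}
\newcommand{\ctime}{\mathrm{Time}}

\title{One-Way Functions and the Limits of Efficient Private Query Release}
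\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A noisy histogram over a data universe $\cX$ answers any counting query with error $O(\sqrt{|\cX|}/\eps)$. For queries given by small circuits, exponential-time algorithms do far better. We ask whether an efficient algorithm can do better, if it may use any representation of its answers and may run in time polynomial in $|\cX|$. The only previous negative result for polynomial-size universes (Kowalczyk, Malkin, Ullman, Zhandry, TCC 2016) assumed indistinguishability obfuscation and required $|\cX|$ to be about $n^7$ for datasets of $n$ rows.

We show that the answer is governed by one-way functions. If they exist, every efficient differentially private algorithm for small circuits has per-query error $\Omega(\min\{n,\sqrt{|\cX|}/\eps\})$, so the noisy histogram is optimal up to a constant factor. The proof uses neither obfuscation nor traitor tracing. Conversely, suppose that (infinitely-often) one-way functions do not exist. Then for every efficiently samplable distribution of a dataset and a size-$\lambda$ query over a universe of size $\poly(\lambda)$, an efficient algorithm achieves pure differential privacy and any constant relative error from $\lambda^3$ rows. Thus on samplable instances, the exponent of $|\cX|$ in the number of rows needed by efficient algorithms is either $1/2$ or $0$, according to whether one-way functions exist.
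\end{abstract}

\section{Introduction}\label{sec:intro}

An algorithm for {\em differential privacy} \cite{DMNS06} is useful only if it can be run, and if its output can be read, in a reasonable amount of time. Balcer and Vadhan \cite{BV18} studied these requirements for histograms. They gave private algorithms that use discrete arithmetic and strict polynomial time. They also showed that the representation of the output matters: a succinct description of a dense histogram achieves an error on each bin that no synthetic dataset can match. They closed by asking whether such representations can also overcome the {\em computational} limitations of synthetic data for richer families of counting queries. This paper studies that question for the family of all queries computed by small circuits.

We begin with the privacy requirement.

\begin{definition}[\cite{DMNS06}]
A randomized algorithm $\cM$ on datasets in $\cX^n$ is {\bf $(\eps,\delta)$-differentially private} if $\Pr[\cM(D)\in W]\le e^{\eps}\Pr[\cM(D')\in W]+\delta$ for all sets $W$ and all datasets $D,D'$ that differ in one row. The case $\delta=0$ is called {\bf pure} differential privacy.
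\end{definition}

A predicate $q:\cX\to\zo$ defines the {\em counting query} $q(D)=\sum_i q(D_i)$. In {\em query release}, $\cM$ publishes a summary of $D$, from which an evaluator later estimates $q(D)$ for any $q$ in a family $\cQ$. Write $N=|\cX|$, and let $\cQ$ consist of the circuits of size $\lambda$, where $N$ is a large polynomial in $\lambda$. There are two classical algorithms.

\begin{description}
\item[The Noisy Histogram:] Add independent noise to each of the $N$ bins, and answer $q$ by summing the bins that satisfy it. This takes time $\poly(n,N)$ and has per-query error $O(\sqrt N/\eps)$. It needs $n\gtrsim\sqrt N$ rows.
\item[Exhaustive Search:] The algorithm of Blum, Ligett and Roth \cite{BLR13} needs only $n=\tilde O(\lambda)$ rows, for constant $\eps$ and constant relative error. Its running time is exponential. Private multiplicative weights \cite{HR10} takes time $\poly(n,N,|\cQ|)$, which is still exponential in $\lambda$.
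\end{description}

Recent work has improved the error under pure privacy \cite{Fit26,Zou26}, and the running time for families of bounded treewidth \cite{GGKKKM26}. For general circuits the gap between the two algorithms remains.

If the summary must be a synthetic dataset, one-way functions are known to rule out efficient algorithms \cite{DNRRV09,UV11}. Arbitrary summaries are harder to rule out, and known results go through traitor tracing, following Dwork, Naor, Reingold, Rothblum and Vadhan \cite{DNRRV09}. Ullman \cite{Ull13} used one-way functions to prove hardness for $n^{2+o(1)}$ queries that are given as input along with the dataset. For a fixed family, Kowalczyk, Malkin, Ullman and Wichs \cite{KMUW18} proved hardness from one-way functions, with a universe of superpolynomial size. The traitor-tracing schemes of \cite{BZ14,GKW18} also give superpolynomial universes. None of these results excludes an algorithm running in time $\poly(n,N,\log|\cQ|)$. To our knowledge, the only one that does is due to Kowalczyk, Malkin, Ullman and Zhandry \cite{KMUZ16}. It assumes indistinguishability obfuscation and takes $N=\tilde O(n^7)$.

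Our first result removes obfuscation and finds the optimal error up to a constant factor.

\begin{theorem}[Optimality of the Noisy Histogram, informal statement of Thms.~\ref{thm:upper} and \ref{thm:lower}]\label{thm:intro-lower}
Assume that one-way functions exist. Let $N,n,1/\eps\le\poly(\lambda)$, $\eps\le1$ and $\delta\le 1/(20n)$. Among polynomial-time $(\eps,\delta)$-differentially private algorithms for the circuits of size $\lambda$, with polynomial-time evaluators, the best achievable per-query error is
\[
\Theta\big(\min\{n,\ \sqrt N/\eps\}\big).
\]
\end{theorem}

So for general circuits, no representation improves on the noisy histogram, even with approximate privacy. Hardness begins at $N=O(n^2)$. Under subexponentially hard one-way functions the gap becomes exponential. For $d$-bit rows and circuits of size $\poly(d)$, algorithms with running time $2^{O(d)}$ need $\Omega(2^{d/2})$ rows, whereas $\poly(d)$ rows suffice with unlimited time (Corollary~\ref{cor:subexp}).

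The hard instance is simple. We build a random query $q$ from a pseudorandom function, and choose the rows at random among the points where $q$ takes a secret value $b$. The difficulty is that the evaluator sees all the keys in $q$, and the rows essentially determine those keys. In the analysis we therefore pair each key with a second, hidden key. A query selects one key from every pair, and we construct one dataset that is consistent with {\em all} selections. The selection can then be made after the summary has been computed. As a function of the selection, the value of the query at a point of $\cX$ is a Walsh character, so Parseval's identity prevents the evaluator from correlating with many points. Privacy implies that a row of the dataset behaves like a typical point. A derivative formula turns these two facts into a bound on what the evaluator learns about $b$.

Several of these ingredients have a history. Revealing one key from each pair goes back to Lamport \cite{Lam79}, and underlies bounded-collusion functional encryption \cite{SS10}, the tool used in \cite{KMUW18}. Keys that reveal an inner product appear in constrained pseudorandom functions \cite{Ser24}. We assign keys to rows using the Nisan--Wigderson design \cite{NW94}. The derivative formula is in the spirit of fingerprinting arguments \cite{BUV14,DSSUV15}, and the use of Parseval's identity resembles statistical query lower bounds \cite{BFJKMR94}.

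It is natural to ask whether a weaker assumption would suffice, or would at least give a smaller polynomial gap. Our hard instances are efficiently samplable, and for such instances the answer is no.

\begin{theorem}[Private Release without One-Way Functions, informal statement of Thm.~\ref{thm:converse}]\label{thm:intro-converse}
Assume that infinitely-often one-way functions do not exist. Fix constants $\eps,\alpha>0$ and an efficiently samplable distribution of pairs $(D,q)$, where $q$ is a circuit of size $\lambda$, $N\le\poly(\lambda)$ and $n\ge\lambda^3$. Then there is an algorithm, which sees only $D$, achieving:
\begin{itemize}
\item $(\eps,0)$-differential privacy on all datasets.
\item Expected error at most $\alpha n$ on $q$, using a synthetic dataset as its summary.
\item Strict running time $\poly(\lambda)$.
\end{itemize}
\end{theorem}

The query may be correlated with the dataset in any efficiently samplable way. Without one-way functions we can sample from posterior distributions \cite{IL89}, which is the basis of the learning algorithms in \cite{IL90,HN23}. A posterior computed from the data is not private, however. Following the sample-and-aggregate approach \cite{NRS07,PAEGT17}, we split the rows into blocks and let each block predict a further row. The predictions can be combined privately if they are not much larger than a public reference distribution. If they are much larger, we privately improve the reference distribution, using the exponential mechanism \cite{MT07} and Occam's razor \cite{BEHW87}. Each step invokes an inverter for all the previous steps, so, as in \cite{BHT18}, we can afford only a constant number of steps. We arrange for each step to gain a polynomial factor.

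Together, the two results characterize one-way functions.

\begin{theorem}[Dichotomy, from Thms.~\ref{thm:samplable} and \ref{thm:converse}]\label{thm:intro-dichotomy}
Consider efficiently samplable pairs $(D,q)$ in which $q$ is a circuit of size $\lambda$.
\begin{itemize}
\item If infinitely-often one-way functions exist, then for every $C$ there is such a distribution with $N=\Theta(\lambda^C)$ and $n=\Theta(\sqrt N)$ on which every efficient $(1,1/(20n))$-differentially private mechanism has expected error at least $n/5$, for infinitely many $\lambda$.
\item Otherwise, for every $C$, every such distribution with $N\le\lambda^C$ and $n\ge\lambda^3$ admits an efficient $(1,0)$-differentially private mechanism with expected error at most $n/100$, for all large $\lambda$.
\end{itemize}
\end{theorem}

Our lower bound concerns general circuits, and says nothing about particular families such as marginals. Theorem~\ref{thm:intro-converse} is an average-case statement, and we do not know whether it extends to exponentially large universes. Finally, \cite{KMUZ16} also uses obfuscation to prove hardness for a fixed family of polynomially many queries over an exponentially large universe. Whether one-way functions suffice in that setting remains open.

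\section{Preliminaries}\label{sec:pre}

We write $[r]=\{1,\dots,r\}$, and $\log$ has base $2$. The data universe is $\cX=\zo^d$, and $N=2^d$. Statistical distance is denoted by $\Delta$.

\subsection{Differential Privacy}

We use the following standard properties (see \cite{Vad17}). Differential privacy is preserved by post-processing. Under adaptive composition of pure differentially private algorithms, the parameters $\eps$ add. If $\cM$ is $(\eps,\delta)$-differentially private and $k\eps\le1$, then the privacy inequality holds with parameters $(1,ek\delta)$ for datasets that differ in $k$ rows. Finally, if $D,D'$ differ in at most one row and $g$ takes values in $[0,1]$, then
\begin{equation}\label{eq:dp}
\E[g(\cM(D))]\le e^\eps\cdot\E[g(\cM(D'))]+\delta .
\end{equation}

\subsection{Query Release}

Let $\cQ_{d,s}$ be the family of Boolean circuits with $d$ inputs and size at most $s$. For a distribution $\mu$ on $\cX$, let $q(\mu)=\sum_x\mu(x)q(x)$. A {\bf mechanism} is a pair of randomized algorithms. The first, $\cM$, maps a dataset to a string called the {\bf summary}. The second, $\Eval$, maps a summary and a circuit to a rational number. The mechanism is private if $\cM$ is.

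\begin{definition}
A mechanism has {\bf $(a,\beta)$-per-query accuracy} for $\cQ$ if
\[
\forall D\in\cX^n\ \ \forall q\in\cQ\qquad \Pr\big[\,|\Eval(\cM(D),q)-q(D)|\le a\,\big]\ge1-\beta .
\]
\end{definition}

This extends the per-query accuracy of \cite{BV18} from bins to queries. It is weaker than being accurate on all queries simultaneously, so our lower bounds cover that notion too.

\subsection{Model of Computation}

Unless stated otherwise, $d$, $n$ and $1/\eps$ are positive integers computable from $1^\lambda$ in polynomial time, and $N,n,1/\eps\le\poly(\lambda)$. An algorithm is {\bf efficient} if it is uniform, receives $1^\lambda$, and always halts in time $\poly(\lambda)$. A mechanism is efficient if both of its algorithms are.

As in \cite{BV18}, algorithms may draw a uniformly random integer from any given range. They can therefore sample exactly from explicit rational distributions. Inside cryptographic reductions these draws are simulated with random bits. The resulting statistical error can be made exponentially small, and we ignore it.

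\subsection{One-Way Functions}

A polynomial-time function is {\bf one-way} if every probabilistic polynomial-time algorithm inverts it on a random input with negligible probability. It is {\bf infinitely-often one-way} if, for every such algorithm and every polynomial $p$, the success probability is below $1/p$ on infinitely many input lengths.

Let $F:\zo^\kappa\times\zo^d\to\zo$ be a keyed function. The {\bf advantage} of a distinguisher against $F$ is the absolute difference between its acceptance probabilities when its oracle is $F(k,\cdot)$, for a random key $k$, and when its oracle is a random function. The next lemma comes from using a small power of $\lambda$ as the security parameter in the standard constructions.

\begin{lemma}[\cite{HILL99,GGM86}]\label{lem:prf}
Let $d=O(\log\lambda)$. If one-way functions exist, there is a keyed function $F$, with efficiently constructible circuits of size at most $\sqrt\lambda$, against which every efficient distinguisher has negligible advantage. If infinitely-often one-way functions exist, there is such an $F$ against which every efficient distinguisher has advantage below $1/p(\lambda)$ for infinitely many $\lambda$, for every polynomial $p$.
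\end{lemma}

\begin{lemma}[\cite{IL89}]\label{lem:post}
Assume that infinitely-often one-way functions do not exist. For every efficiently samplable pair $(Y,Z)$ and every polynomial $p$, there is an efficient algorithm ${\tt Post}$ with $\Delta\big((Y,Z),(Y,{\tt Post}(Y))\big)\le1/p(\lambda)$ for all large $\lambda$.
\end{lemma}

We use Lemma~\ref{lem:post} in two forms.

\begin{lemma}\label{lem:tools}
Assume that infinitely-often one-way functions do not exist, and let $(Y,Z)$ be efficiently samplable. The following hold for all large $\lambda$.
\begin{enumerate}[label=\roman*.]
\item If $Z\in\cX$, there is an efficient deterministic algorithm ${\tt Predict}(y;\omega)$ that always outputs a rational probability vector on $\cX$ and satisfies
$\E\big[\Delta({\tt Predict}(Y;\omega),\mathrm{Law}(Z\mid Y))\big]\le1/\lambda$,
where $\omega$ is an independent uniform string.
\item For every efficient predicate $V$, there is an efficient algorithm ${\tt Find}$ with
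$\Pr[V(Y,Z)=1\text{ and }V(Y,{\tt Find}(Y))=0]\le1/\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of {\it i}]
Take ${\tt Post}$ with error $1/(2\lambda)$, replacing any output outside $\cX$ by a fixed element. Output the empirical distribution of $N\lambda^2$ runs of ${\tt Post}(y)$, with coins taken from $\omega$. Its expected distance from the law of ${\tt Post}(y)$ is at most $\frac12\sqrt{N/(N\lambda^2)}=1/(2\lambda)$.
\end{proof}

\begin{proof}[Proof of {\it ii}]
Apply Lemma~\ref{lem:post} to the pair $((Y,V(Y,Z)),Z)$ and let ${\tt Find}(y)={\tt Post}(y,1)$. Under the true distribution, the event that the flag is $1$ while the last component violates $V$ has probability $0$.
\end{proof}

\section{The Noisy Histogram}\label{sec:upper}

The upper bound is well known, but the bounded histograms of \cite{BV18} need a small change before their bins can be summed. They clamp each count to $[0,n]$, which biases every empty bin upward. We shift the counts away from the boundary first.

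Let $\mathrm{Geo}(\sigma)$ be the distribution on the integers with mass proportional to $e^{-|z|/\sigma}$ \cite{GRS12}. By \cite[Theorem 4.7]{BV18}, there is a $\sigma\in[2/\eps,\,9/(2\eps))$ for which $c+\mathrm{Geo}(\sigma)$, clamped to $[0,n']$, can be sampled exactly in time $\poly(n',\log(1/\eps))$ for every $c\in\{0,\dots,n'\}$.

\begin{theorem}\label{thm:upper}
There is an efficient mechanism ${\tt NoisyHistogram}$ with the following properties:
\begin{enumerate}[label=\roman*.]
\item It is $(\eps,0)$-differentially private.
\item It has $(16\sqrt N/\eps,\,1/3)$-per-query accuracy for $\cQ_{d,\lambda}$.
\end{enumerate}
\end{theorem}

\begin{alg}
${\tt NoisyHistogram}(D)$ for $D\in\cX^n$
\begin{enumerate}
\item Let $b=5(d+3)/\eps$. For $x\in\cX$, let $c_x$ be the number of rows equal to $x$.
\item For each $x$, sample $c_x+b+\mathrm{Geo}(\sigma)$ clamped to $[0,n+2b]$, and subtract $b$ to obtain $\tilde c_x$.
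\item Release $(\tilde c_x)_{x\in\cX}$. The evaluator answers $q$ with $\sum_x q(x)\tilde c_x$.
\end{enumerate}
\end{alg}

\begin{proof}[Proof of {\it i}]
Changing a row changes two counts by one each, at a cost of $1/\sigma\le\eps/2$ per count. Clamping is post-processing.
\end{proof}

\begin{proof}[Proof of {\it ii}]
A given bin is clamped with probability at most $e^{-b/\sigma}\le1/(6N)$. If no bin is clamped, the error is a sum of at most $N$ independent centered variables, each with variance $1/(2\sinh^2(1/(2\sigma)))\le2\sigma^2<41/\eps^2$. By Chebyshev's inequality, this sum exceeds $16\sqrt N/\eps$ in absolute value with probability less than $1/6$.
\end{proof}

Answering $0$ has error at most $n$. This gives the upper bound in Theorem~\ref{thm:intro-lower}.

\section{Lower Bounds from One-Way Functions}\label{sec:lower}

In this section we construct datasets on which a query has value either $0$ or $m$, and show that a private summary barely helps to decide which. The main statement is an unconditional reduction.

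\begin{theorem}\label{thm:core}
Let $m$ be a power of two with $4m^2\le N$, and let $F$ be a keyed function computed by a circuit of size $s$. There is an algorithm ${\tt Hard}_{F,m}(b)$, for $b\in\zo$, that outputs a dataset $D\in\cX^m$ and a circuit $q$ and has the following properties:
\begin{enumerate}[label=\roman*.]
\item It runs in time $\poly(m,d,s)$. The circuit $q$ has size $s\cdot\poly(d)$, and $q(D)=bm$.
\item Let $\cM$ be $(\eps,\delta)$-differentially private on $\cX^m$, and let $T$ be a randomized algorithm with outputs in $\{-1,1\}$. Put $t_b=\E[T(\cM(D),q)]$ for $(D,q)\sim{\tt Hard}_{F,m}(b)$. Then
\[
|t_1-t_0|\le \frac{6e^\eps m}{\sqrt N}+2m\delta+8md^2\eta ,
\]
where $\eta$ is the advantage against $F$ of a uniform distinguisher that runs $\cM$ and $T$ once each and uses $\poly(m,d,s)$ additional time.
\end{enumerate}
\end{theorem}

\subsection{The Hard Instance}

Let $r=d-1-\log m$, so that $N=2m\cdot2^r$ and $m\le 2^r$. We write an element of $\cX$ as $(j,v,w)$, with $j\in\{0,\dots,m-1\}$, $v\in\zo$ and $w\in\zo^r$. Let $\cX_j$ be the set of elements with first component $j$.

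Let $\F$ be the field whose size is the least power of two that is at least $d$, and fix $r$ distinct points of $\F$. Read the base-$|\F|$ digits of $j$ as the coefficients of a polynomial over $\F$, with the least significant digit as the constant term. Let $C_\ell(j)$ be the value of this polynomial at the $\ell$-th point. We call a pair in $[r]\times\F$ a {\bf slot}. There are at most $2d^2$ slots, and index $j$ uses the $r$ slots $(\ell,C_\ell(j))$.

\begin{alg}
${\tt Hard}_{F,m}(b)$ for $b\in\zo$
\begin{enumerate}
\item For each slot $(\ell,y)$, choose a uniform bit $A_{\ell,y}$ and a uniform key $k_{\ell,y}$.
\item Let $q$ be a circuit for
\[
q(j,v,w)=v\oplus\bigoplus_{\ell=1}^r\Big(A_{\ell,C_\ell(j)}\,w_\ell\ \oplus\ F\big(k_{\ell,C_\ell(j)},j\big)\Big).
\]
\item For each $j$, let row $D_j$ be uniform on $\{x\in\cX_j: q(x)=b\}$. That is, choose $w$ uniformly and solve for $v$.
\item Return $(D,q)$.
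\end{enumerate}
\end{alg}

Part {\it i} of Theorem~\ref{thm:core} is immediate. For Part {\it ii} we use a second sampler, in which the dataset does not depend on $A$.

\begin{alg}
${\tt Coupled}_{F,m}(b)$ for $b\in\zo$
\begin{enumerate}
\item For each slot $(\ell,y)$, choose two uniform keys $K_{\ell,y,0}$ and $K_{\ell,y,1}$. Write $z_{j,\ell,c}=F(K_{\ell,C_\ell(j),c},j)$.
\item For each $j$, let $D_j=(j,v^j,w^j)$, where
\[
w^j_\ell=z_{j,\ell,0}\oplus z_{j,\ell,1}\qquad\text{and}\qquad v^j=b\oplus\bigoplus_{\ell=1}^r z_{j,\ell,0}.
\]
\item Choose uniform bits $A_{\ell,y}$, set $k_{\ell,y}=K_{\ell,y,A_{\ell,y}}$, and let $q=q_{K,A}$ be the circuit from Step 2 of ${\tt Hard}$.
\item Return $(D,q)$.
\end{enumerate}
\end{alg}

For either value of a bit $a$ we have $a\,w^j_\ell\oplus z_{j,\ell,a}=z_{j,\ell,0}$. Hence $q_{K,A}(D_j)=b$ for {\em every} $A$. Since $q_{K,A}$ is affine in $(v,w)$, it follows that
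\begin{equation}\label{eq:affine}
q_{K,A}(j,v,w)=b\oplus v\oplus v^j\oplus\bigoplus_{\ell=1}^r A_{\ell,C_\ell(j)}\,(w_\ell\oplus w^j_\ell).
\end{equation}

\subsection{Analysis}

Let $\chi_q=2q-1$. The following experiment inserts a random point into a partly randomized dataset, and measures the correlation between $T$ and the value of the query at that point.

\begin{alg}
${\tt Probe}(D,q)$ for a circuit $q$ and a dataset with $D_i\in\cX_i$ for all $i$
\begin{enumerate}
\item Choose $p$ uniformly from $[0,1]$. Form $D'$ by independently keeping each row $D_i$ with probability $p$, and otherwise replacing it with a uniform element of $\cX_i$.
\item Choose a uniform index $j$ and a uniform $X\in\cX_j$. Let $D''$ be $D'$ with row $j$ replaced by $X$.
\item Return $T(\cM(D''),q)\cdot\chi_q(X)$.
\end{enumerate}
\end{alg}

No real numbers are needed to run this experiment. The dataset $D''$ has the same distribution if we order the indices uniformly at random and keep exactly the rows that precede $j$.

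Let $G$ be the expectation of ${\tt Probe}(D,q)$ when $b$ is uniform and $(D,q)\sim{\tt Hard}_{F,m}(b)$. Let $G^*$ be the same expectation with ${\tt Coupled}$ in place of ${\tt Hard}$.

\begin{lemma}\label{lem:derivative}
$t_1-t_0=2m\,G$.
\end{lemma}

\begin{lemma}\label{lem:hybrid}
$|G-G^*|\le4d^2\eta$, where $\eta$ is the advantage of a distinguisher as in Theorem~\ref{thm:core}.
\end{lemma}

\begin{lemma}\label{lem:parseval}
$|G^*|\le 3e^\eps/\sqrt N+\delta$.
\end{lemma}

These lemmas give $|t_1-t_0|\le2m(|G^*|+|G-G^*|)$, and Part {\it ii} of Theorem~\ref{thm:core} follows. We now prove them in order.

\begin{proof}[Proof of Lemma~\ref{lem:derivative}]
Fix $q$. It is balanced on each $\cX_j$, so for $\theta\in[-1,1]$ the function $(1+\theta\chi_q(x))/|\cX_j|$ is a probability distribution on $\cX_j$. Let $D^\theta$ have independent rows with these distributions, and let $f(\theta)=\E[T(\cM(D^\theta),q)]$. The dataset $D^{\theta}$ with $\theta=2b-1$ is the one produced by ${\tt Hard}(b)$, so $t_1-t_0$ is the average of $f(1)-f(-1)$ over $q$.

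The function $f$ is a polynomial. Differentiating the product of the row distributions gives
\[
f'(\theta)=\sum_j\E\big[T(\cM(D^{\theta}_{j\leftarrow X}),q)\,\chi_q(X)\big],
\]
where in the $j$-th term, row $j$ is replaced by a uniform $X\in\cX_j$. In ${\tt Probe}$, the dataset $D'$ is distributed as $D^\theta$ with $\theta=(2b-1)p$, and this value is uniform on $[-1,1]$. So, given $q$, the expected output is $\frac1{2m}\int_{-1}^1f'(\theta)\,d\theta=\frac1{2m}(f(1)-f(-1))$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hybrid}]
In ${\tt Coupled}$, let $k'_{\ell,y}=K_{\ell,y,1-A_{\ell,y}}$. The bits $A_{\ell,y}$ and the keys $k_{\ell,y}$ and $k'_{\ell,y}$ are uniform and mutually independent, and $q$ does not involve $k'$. The dataset is determined by
\[
w^j_\ell=F(k_{\ell,C_\ell(j)},j)\oplus F(k'_{\ell,C_\ell(j)},j)\qquad\text{and}\qquad q(j,v^j,w^j)=b .
\]
It can thus be generated with only oracle access to the functions $F(k'_{\ell,y},\cdot)$.

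Replace these functions by independent random functions. Distinct pairs $(j,\ell)$ use different functions or different inputs. All the bits $w^j_\ell$ therefore become uniform, and independent of each other and of $q$. The result is exactly ${\tt Hard}(b)$.

Now make the replacements one slot at a time. The distinguisher picks a random slot and uses its oracle there. It uses random functions in the earlier slots and random keys in the later ones. It chooses $b$ at random, builds $(D,q)$, and accepts if ${\tt Probe}(D,q)=1$. Its advantage is $|G-G^*|/(2r|\F|)$, and $r|\F|\le2d^2$.
\end{proof}

For the last lemma we need one property of the assignment of slots. For $u\in\zo^r$, let
\[
B(j,u)=\{(\ell,C_\ell(j)):u_\ell=1\}.
\]

\begin{lemma}\label{lem:design}
The number of tuples $(j,u,j',u')$ with $B(j,u)=B(j',u')$ is at most $4m\cdot2^r$.
\end{lemma}

\begin{proof}
The equality holds exactly when $u'=u$ and $C_\ell(j')=C_\ell(j)$ for all $\ell$ with $u_\ell=1$. Fix $j$ and $u$, and let $|u|$ be the weight of $u$. Let $h\ge1$ be least with $m\le|\F|^h$. As $j'$ varies, the leading coefficient (of degree $h-1$) takes $m/|\F|^{h-1}$ values, and the other $h-1$ coefficients are unrestricted. By interpolation, the number of solutions $j'$ is $m/|\F|^{|u|}$ if $|u|\le h-1$, and is $1$ otherwise. Summing over $u$ gives at most
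\[
2^r+m(1+1/|\F|)^r\le2^r+3m\le4\cdot2^r .
\]
Summing over $j$ completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:parseval}]
Fix $b$, the keys $K$ and the dataset $D'$. None of these depends on $A$. For a summary $S$, let $\varphi_S(A)=\E[T(S,q_{K,A})]\in[-1,1]$, where the expectation is over the coins of $T$. For a set $B$ of slots, let
\[
\hat\varphi_S(B)=\E_A\Big[\varphi_S(A)\prod_{(\ell,y)\in B}(-1)^{A_{\ell,y}}\Big].
\]
Parseval's identity gives $\sum_B\hat\varphi_S(B)^2\le1$ for every $S$.

Now also fix $X=(j,v,w)$. The summary $\cM(D'')$ is independent of $A$. By \eqref{eq:affine}, $\chi_{q_{K,A}}(X)$ is, up to a sign that does not depend on $A$, the character indexed by $B(j,w\oplus w^j)$. So the expected output of ${\tt Probe}$ has absolute value at most
\[
\E_{S\sim\cM(D'')}\big|\hat\varphi_S(B(j,w\oplus w^j))\big|
\ \le\ e^\eps\cdot\E_{S\sim\cM(D')}\big|\hat\varphi_S(B(j,w\oplus w^j))\big|+\delta .
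\]
Here we used \eqref{eq:dp}, since $D'$ and $D''$ differ in at most one row.

On the right-hand side, the distribution of $S$ no longer depends on $X$. Average over $X$, noting that $(j,w\oplus w^j)$ is uniform. Let $\mathrm{mult}(B)$ be the number of pairs $(j,u)$ with $B(j,u)=B$. For every $S$, the Cauchy--Schwarz inequality and Lemma~\ref{lem:design} give
\[
\frac1{m2^r}\sum_{j,u}\big|\hat\varphi_S(B(j,u))\big|
\le\frac1{m2^r}\Big(\sum_B\mathrm{mult}(B)^2\Big)^{1/2}
\le\frac{2}{\sqrt{m2^r}}=\frac{2\sqrt2}{\sqrt N}\le\frac3{\sqrt N}.
\]
Averaging over $b$, $K$ and $D'$ proves the lemma.
\end{proof}

\subsection{Consequences for Query Release}

We first apply Theorem~\ref{thm:core} directly, to obtain hardness on a samplable distribution.

\begin{theorem}\label{thm:samplable}
Assume that infinitely-often one-way functions exist. Let $d\ge14$, and let $n$ be the largest power of two that is at most $\sqrt N/100$. There is an efficiently samplable distribution of pairs $(D,q)$, with $D\in\cX^n$ and (for large $\lambda$) $q\in\cQ_{d,\lambda}$, such that every efficient $(1,1/(20n))$-differentially private mechanism satisfies
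\[
\E\,\big|\Eval(\cM(D),q)-q(D)\big|\ge n/5
\]
for infinitely many $\lambda$. If one-way functions exist, this holds for all large $\lambda$.
\end{theorem}

\begin{proof}
Take $F$ from Lemma~\ref{lem:prf}, and run ${\tt Hard}_{F,n}(b)$ with $b$ uniform. The circuit has size $\sqrt\lambda\cdot\poly(d)\le\lambda$. Let $T(S,q)=1$ if $\Eval(S,q)>n/2$, and $T(S,q)=-1$ otherwise. By Theorem~\ref{thm:core}, $t_1-t_0\le 6e/100+1/10+8nd^2\eta$. By Lemma~\ref{lem:prf}, this is at most $0.3$ for the stated values of $\lambda$. Then $T\ne2b-1$ with probability $1/2-(t_1-t_0)/4>0.4$, and in that case the error is at least $n/2$.
\end{proof}

Copying and padding rows gives the tight bound for all $n$ and $\eps$.

\begin{theorem}\label{thm:lower}
Assume that one-way functions exist, and let $d\ge14$. Consider any efficient $(\eps,1/(20n))$-differentially private mechanism. For all large $\lambda$, if it has $(a,1/3)$-per-query accuracy for $\cQ_{d,\lambda}$, then
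\[
a\ge\frac1{400}\cdot\min\Big\{n,\ \frac{\sqrt N}{\eps}\Big\}.
\]
\end{theorem}

\begin{proof}
Let $m$ be the largest power of two that is at most $\min\{n,\sqrt N/100\}$, and let $k=\min\{1/\eps,\lfloor n/m\rfloor\}$. If $k=\lfloor n/m\rfloor$, then $mk\ge n/2$. Otherwise $n\ge2m$, so $m>\sqrt N/200$ and $mk>\sqrt N/(200\eps)$. It therefore suffices to show that $a\ge mk/2$.

Fix $x_0\in\cX$. Given $D\in\cX^m$, let $\cM'$ make $k$ copies of each row, append $n-mk$ copies of $x_0$, and run $\cM$. Then $\cM'$ is $(1,ek/(20n))$-differentially private. Let $T(S,q)=1$ if $\Eval(S,q)-(n-mk)q(x_0)>mk/2$, and $T(S,q)=-1$ otherwise.

Apply Theorem~\ref{thm:core} to $\cM'$ and $T$, with $F$ from Lemma~\ref{lem:prf}. If $a<mk/2$, then accuracy gives $t_1\ge1/3$ and $t_0\le-1/3$. On the other hand, since $mk\le n$,
\[
t_1-t_0\le\frac{6e}{100}+\frac e{10}+8md^2\eta<0.44+8md^2\eta .
\]
As $\eta$ is negligible, this is a contradiction for large $\lambda$.
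\end{proof}

\begin{corollary}\label{cor:subexp}
Assume that, for some $c>0$, there is a function that circuits of size $2^{\kappa^c}$ invert on $\kappa$-bit inputs with probability at most $2^{-\kappa^c}$, for all large $\kappa$, and that is computable in polynomial time. Then there is a constant $C$ such that the bound of Theorem~\ref{thm:lower} holds, for all large $d$, for the family $\cQ_{d,d^C}$ and all mechanisms running in time $2^{O(d)}$, with $n,1/\eps\le2^{O(d)}$.
\end{corollary}

\begin{proof}
Under this assumption, the constructions of \cite{HILL99,GGM86} give a keyed function of size $\poly(d)$ against which circuits of size $2^{d^2}$ have advantage at most $2^{-d^2}$. Use it in the preceding proof.
\end{proof}

\section{Private Release without One-Way Functions}\label{sec:converse}

We now show that the hardness disappears if one-way functions can be inverted. We assume throughout this section that infinitely-often one-way functions do not exist, and that $\lambda$ is sufficiently large.

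\begin{theorem}\label{thm:converse}
Let $C\ge1$ and $\eps,\alpha>0$ be constants with $1/\alpha$ an integer. Let $N\le\lambda^C$ and $n\ge\lambda^3$, and let ${\tt Samp}$ be an efficient algorithm that outputs a pair $(D,q)\in\cX^n\times\cQ_{d,\lambda}$. There is an efficient algorithm ${\tt Synthesize}:\cX^n\to\cX^{\hat n}$, with $\hat n$ a constant, that has the following properties:
\begin{enumerate}[label=\roman*.]
\item It is $(\eps,0)$-differentially private.
\item For $(D,q)\sim{\tt Samp}$ and $\hat D\sim{\tt Synthesize}(D)$,
\[
\E\,\Big|\frac{q(\hat D)}{\hat n}-\frac{q(D)}n\Big|\le5\alpha .
\]
\end{enumerate}
\end{theorem}

We first fix the parameters. Let $h_0=O(\lambda\log\lambda)$ be an upper bound on the number of bits needed to describe the pair $(q,q(D))$. Let $\cZ=\cX\times\{0,\dots,d\}$, and set
\begin{align*}
K&=\lceil h_0/\alpha^2\rceil, & B&=\lceil\sqrt\lambda\,\rceil, & g&=\lceil\lambda^{7/4}\rceil,\\
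\Gamma&=\lceil\log(\lambda^3|\cZ|)\rceil, & \tau&=2g\Gamma, & L&=\tau/\alpha,\\
t&=\lceil(2/\alpha)\ln|\cZ|\rceil+1, & m&=\lceil B(dKt+\log\lambda)\rceil, & J&=\lceil3C/\alpha\rceil .
\end{align*}
Let $H$ be a constant with $B^H>|\cZ|\cdot8^\Gamma$. Such a constant exists because the right-hand side is $\poly(\lambda)$. Note that $t=O(\log\lambda)$, $m=\tilde O(\lambda^{3/2})$ and $LK=\tilde O(\lambda^{11/4})<n$.

The algorithm uses $L$ blocks of $K$ rows each. Every block produces a distribution on $\cX$. The following lemma privately finds one distribution that nearly dominates most of them at every point.

\begin{lemma}\label{lem:cover}
Suppose that an efficient sampler outputs a string $Y$ and tuples $R_1,\dots,R_L\in\cX^k$, where $k\le K$ is determined by $Y$. Let $\nu(Y,R)$ be a rational probability vector on $\cX$ that is efficiently and deterministically computable from $Y$ and any $R\in\cX^k$. Write $\nu_i=\nu(Y,R_i)$. There is an efficient algorithm ${\tt Cover}(Y,R_1,\dots,R_L)$ that outputs a rational probability vector $\mu'$ on $\cX$ and has the following properties:
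\begin{enumerate}[label=\roman*.]
\item For every fixed $Y$, it is $(2Hm/g,0)$-differentially private with respect to changing one tuple $R_i$.
\item On inputs drawn from the sampler, the following holds with probability at least $1-3H/\lambda$. For every $x\in\cX$, all but at most $\alpha L$ indices $i$ satisfy
\[
\nu_i(x)<1/N\qquad\text{or}\qquad\mu'(x)\ge\nu_i(x)/(2Ht).
\]
\end{enumerate}
\end{lemma}

We use this lemma to prove the theorem, and then construct ${\tt Cover}$ in Section~\ref{ssec:cover}.

\subsection{The Algorithm}

\begin{alg}
${\tt Synthesize}(D)$ for $D\in\cX^n$
\begin{enumerate}
\item Let $\mu_1$ be the uniform distribution on $\cX$.
\item For $j$ from $1$ to $J$, do the following:
\begin{enumerate}
\item Choose $k$ uniformly from $\{0,\dots,K-1\}$, and choose a uniform string $\omega$. Permute the rows of $D$ afresh, and divide the first $LK$ rows into $L$ blocks. Let $R_i$ be the first $k$ rows of block $i$, and let $\nu_i={\tt Predict}_j((\mu_j,R_i);\omega)$.
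\item Let $O_i=\{x:\nu_i(x)>B\mu_j(x)\}$. Define the distribution
\[
P_i(x)=\nu_i(x)\cdot\mathbf 1[x\notin O_i]+\nu_i(O_i)\cdot\mu_j(x).
\]
Draw $1/\alpha^2$ independent points from $P=\alpha\mu_j+\frac{1-\alpha}L\sum_iP_i$.
\item Let $\mu'={\tt Cover}_j((\mu_j,k,\omega),R_1,\dots,R_L)$ and $\mu_{j+1}=(\mu_j+\mu')/2$.
\end{enumerate}
\item Release the $\hat n=J/\alpha^2$ points drawn in Step 2b.
\end{enumerate}
\end{alg}

The subroutines are defined by induction on $j$. Consider the sampler that runs ${\tt Samp}$ and the first $j-1$ rounds, chooses $k$ as in Step 2a, and draws rows $x_1,\dots,x_{k+1}$ from $D$ without replacement. We let ${\tt Predict}_j$ be the algorithm of Lemma~\ref{lem:tools} Part {\it i} for predicting $x_{k+1}$ from $(\mu_j,x_1,\dots,x_k)$. We let ${\tt Cover}_j$ be the algorithm of Lemma~\ref{lem:cover} for the sampler that runs ${\tt Samp}$ and then ${\tt Synthesize}$ through Step 2a of round $j$.

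Each subroutine is a fixed algorithm, which is defined on all inputs and has a strict polynomial time bound. The polynomials grow with $j$, but $J$ is a constant. Hence ${\tt Synthesize}$ is efficient.

\begin{proof}[Proof of Theorem~\ref{thm:converse} Part {\it i}]
The permutations and the values $k,\omega$ are independent of the data, so we may fix them. Changing a row then changes at most one $R_i$ in each round.

Given $\mu_j$, we have $0\le P_i\le(B+1)\mu_j$ and $P\ge\alpha\mu_j$. Changing one $R_i$ therefore changes each $P(x)$ by a factor of at most $1+(B+1)/(\alpha L)\le1+(B+1)/g$. The vector $\mu_{j+1}$ is a post-processing of $\mu_j$ and the output of ${\tt Cover}_j$. By composition, the algorithm is pure differentially private with parameter
\[
J\cdot\frac{(B+1)/\alpha^2+2Hm}{g}=\tilde O(\lambda^{-1/4})\le\eps.\qedhere
\]
\end{proof}

For accuracy we need two lemmas. In both, expectations are over ${\tt Samp}$ and the coins of the algorithm. The first says that each block's prediction answers the unseen query. It uses the chain-rule argument familiar from correlation rounding \cite{RT12}.

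\begin{lemma}\label{lem:predict}
In every round and for every $i$, $\ \E\,|q(\nu_i)-q(D)/n|\le\alpha+o(1)$.
\end{lemma}

\begin{proof}
Let $\Theta=(q,q(D))$, and let $x_1,\dots,x_K$ be the rows of block $i$. The permutation is fresh, so given $(D,q,\mu_j)$ these rows are a uniform sample without replacement. By the chain rule for mutual information,
\[
\sum_{k=0}^{K-1}I(\Theta;x_{k+1}\mid\mu_j,x_1,\dots,x_k)=I(\Theta;x_1,\dots,x_K\mid\mu_j)\le h_0 .
\]
Let $\pi$ be the law of $x_{k+1}$ given $(\mu_j,R_i)$, and let $\pi'$ be its law given $(\Theta,\mu_j,R_i)$. Since $k$ is uniform, the inequalities of Pinsker and Jensen give $\E\,\Delta(\pi,\pi')\le\sqrt{h_0/(2K)}\le\alpha$. By the choice of ${\tt Predict}_j$, we have $\E\,\Delta(\nu_i,\pi)\le1/\lambda$. Finally,
\[
q(\pi')=\frac{q(D)-q(R_i)}{n-k},
\]
which is within $K/n=o(1)$ of $q(D)/n$.
\end{proof}

The second lemma says that in most rounds, little mass is moved in Step 2b.

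\begin{lemma}\label{lem:clip}
Let $\gamma_j$ be the expectation of $\frac1L\sum_i\nu_i(O_i)$ in round $j$. Then $\frac1J\sum_j\gamma_j\le2\alpha+o(1)$.
\end{lemma}

\begin{proof}
Let $x$ be the row of $D$ at a uniform position, and let $i$ be uniform in $[L]$. Both choices are independent of everything else. Let $\rho_j$ be the probability that $x\in O_i$ in round $j$.

The set $O_i$ is determined by $(\mu_j,R_i,\omega)$. Unless the position of $x$ is one of those in $R_i$, which has probability at most $K/n$, the row $x$ is distributed as $x_{k+1}$. Together with the guarantee of ${\tt Predict}_j$, this gives $\gamma_j\le\rho_j+K/n+1/\lambda$. So it suffices to bound the average of the $\rho_j$.

Define $\Phi_j=\E[\log(1/\mu_j(x))]$. Then $\Phi_1=d\le C\log\lambda$ and $\Phi_{J+1}\ge0$. We always have $\mu_{j+1}\ge\mu_j/2$, and so $\mu_j\ge2^{-J}/N$. In particular, $x\in O_i$ implies $\nu_i(x)\ge1/N$, because $B\ge2^J$. By Lemma~\ref{lem:cover} Part {\it ii}, with probability at least $\rho_j-\alpha-3H/\lambda$ we have both $x\in O_i$ and $\mu'(x)\ge\nu_i(x)/(2Ht)$. In that event,
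\[
\mu_{j+1}(x)\ge\frac{\mu_j(x)}2\cdot\frac B{2Ht}\ge\frac{\mu_j(x)}2\cdot\lambda^{1/3}.
\]
Therefore
\[
\Phi_{j+1}\le\Phi_j+1-\Big(\rho_j-\alpha-\frac{3H}\lambda\Big)\frac{\log\lambda}3 .
\]
Summing over $j$ gives $\frac1J\sum_j\rho_j\le\alpha+3C/J+o(1)\le2\alpha+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:converse} Part {\it ii}]
Consider round $j$. The points drawn from $P$ are independent of $q$ given $P$. So the mean of $q$ on these points differs from $q(P)$ by at most $\alpha/2$ in expectation. Since $\Delta(P_i,\nu_i)\le\nu_i(O_i)$,
\[
\Big|q(P)-\frac1L\sum_iq(\nu_i)\Big|\le\alpha+\frac1L\sum_i\nu_i(O_i).
\]
By Lemma~\ref{lem:predict}, the expected distance of the round's mean from $q(D)/n$ is at most $\alpha/2+\alpha+\gamma_j+\alpha+o(1)$. Averaging over the rounds and applying Lemma~\ref{lem:clip} gives $9\alpha/2+o(1)\le5\alpha$.
\end{proof}

\subsection{Construction of {\tt Cover}}\label{ssec:cover}

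It remains to prove Lemma~\ref{lem:cover}. Fix $Y$, and for $R\in\cX^k$ define
\[
G(R)=\{(x,l)\in\cZ:\ \nu(Y,R)(x)\ge2^{-l}\}.
\]
A {\bf list} is a sequence of $t$ elements of $\cX^k$. It {\bf covers} $z\in\cZ$ if $z\in G(R)$ for one of its members $R$. Let $c(z)=|\{i:z\in G(R_i)\}|$, and call $z$ {\bf heavy} if $c(z)\ge\tau$. Our goal is to cover every heavy element.

One list covers all $z$ with $c(z)\ge\tau/2=\alpha L/2$. Indeed, by averaging, some $G(R_i)$ contains an $\alpha/2$ fraction of any set of such elements, and $|\cZ|(1-\alpha/2)^t<1$. Let $W$ be the list obtained by choosing the $R_i$ greedily. It is efficiently computable, but it consists of private rows. We will instead release a few elements that $W$ covers, and use an inverter to find some list that covers them.

\begin{alg}
${\tt Cover}(Y,R_1,\dots,R_L)$
\begin{enumerate}
\item Let $w(z)=(1+1/g)^{\min\{c(z),\tau\}}$ for $z\in\cZ$, and let $U=\cZ$.
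\item For $h$ from $1$ to $H$, do the following:
\begin{enumerate}
\item If $U$ is nonempty, draw $m$ independent elements of $U$, with probabilities proportional to $w$.
\item Run ${\tt Find}_h$ on the {\em transcript}, which consists of $Y$, all elements drawn so far, and the lists $W_1,\dots,W_{h-1}$. Let $W_h$ be its output, replaced by a fixed list if it is not a list.
\item Remove from $U$ every element covered by $W_h$.
\end{enumerate}
\item Return the average $\mu'$ of $\nu(Y,R)$ over the $Ht$ members $R$ of $W_1,\dots,W_H$.
\end{enumerate}
\end{alg}

We define ${\tt Find}_h$ by induction on $h$. Run the sampler of Lemma~\ref{lem:cover}, followed by ${\tt Cover}$ through Step 2a of iteration $h$, and output the transcript and the greedy list $W$. Apply Lemma~\ref{lem:tools} Part {\it ii} to this pair, with the predicate ``the second argument is a list that covers all elements drawn in iteration $h$.'' Since $H$ is a constant, and the weights are rationals of polynomial bit length, ${\tt Cover}$ is efficient.

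\begin{proof}[Proof of Lemma~\ref{lem:cover} Part {\it i}]
The set $U$ is determined by the transcript. Changing one $R_i$ changes each $c(z)$ by at most $1$, and so changes each weight by a factor of at most $1+1/g$. Each of the at most $Hm$ draws is therefore $(2/g,0)$-differentially private. Everything else is post-processing.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cover} Part {\it ii}]
Write $w(U)=\sum_{z\in U}w(z)$. For each iteration, we bound the probability that it begins with a heavy element in $U$ and that one of the following three events occurs.

\begin{itemize}
\item {\em $W$ does not cover all the draws.} A heavy element has weight $(1+1/g)^\tau$, while an element not covered by $W$ has weight at most $(1+1/g)^{\tau/2}$. So a single draw is uncovered with probability at most $|\cZ|(1+1/g)^{-g\Gamma}\le|\cZ|2^{-\Gamma}\le\lambda^{-3}$. As $m\le\lambda^2$, this event has probability at most $1/\lambda$.
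\item {\em $W$ covers all the draws, but $W_h$ does not.} This has probability at most $1/\lambda$, by the choice of ${\tt Find}_h$.
\item {\em Some list covers all the draws, but leaves more than a $1/B$ fraction of the weight of $U$ uncovered.} There are at most $2^{dKt}$ lists, and the sets they cover are fixed before the draws. So this has probability at most $2^{dKt}(1-1/B)^m\le1/\lambda$.
\end{itemize}

Thus, with probability at least $1-3H/\lambda$, every iteration that begins with a heavy element in $U$ divides $w(U)$ by at least $B$. Initially $w(U)\le|\cZ|e^{2\Gamma}\le|\cZ|8^\Gamma<B^H$. If a heavy element survived all $H$ iterations, we would end with $w(U)<1$. This is impossible, because every weight is at least $1$. So every heavy element $(x,l)$ is covered by some $W_h$, which implies $\mu'(x)\ge2^{-l}/(Ht)$.

Now fix $x$. If no pair $(x,l)$ is heavy, then $c(x,d)<\tau$, so fewer than $\tau=\alpha L$ indices have $\nu_i(x)\ge1/N$. Otherwise, let $l$ be least such that $(x,l)$ is heavy. Fewer than $\alpha L$ indices have $\nu_i(x)\ge2^{-l+1}$; this follows from minimality if $l\ge1$, and is trivial if $l=0$. Every other index satisfies
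\[
\mu'(x)\ge\frac{2^{-l}}{Ht}>\frac{\nu_i(x)}{2Ht}.\qedhere
\]
\end{proof}

\end{document}
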